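\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\We{\mathrm{We}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Hollow vortex rings of arbitrary thickness by a min-max method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a steady hollow vortex ring with translation speed $W$ and surface speed $q$ exists if and only if $q>W$. The rings have analytic, strictly convex cross-sections, and they range from the thin rings of Hicks to long tubes with a narrow hole. They arise as limits of mountain pass critical points of a regularized Alt-Caffarelli functional, and the Morse index bound forces the cavity to be connected. The same bound allows us to add surface tension, which gives thick bubble rings for all Weber numbers outside a set of finite measure.
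\end{abstract}

\maketitle

\section{Introduction}

Let an ideal fluid of unit density fill the complement in $\R^3$ of a bounded moving cavity $T(t)$. If the flow is irrotational and at rest at infinity, its velocity $\mathbf u$ and pressure $\mathsf p$ satisfy
\[
\begin{cases}
\mathbf u_t+\mathbf u\cdot\nabla \mathbf u=-\nabla \mathsf p & \text{outside } T(t),\\
\dvg \mathbf u=0,\quad \curl \mathbf u=0 & \text{outside } T(t),\\
\mathsf p \text{ is constant} & \text{on } \p T(t),
\end{cases}
\]
and $\p T(t)$ moves with the fluid. A \emph{hollow vortex ring} is an axisymmetric solution without swirl in which $T(t)=T-Wte_x$ for a solid torus of revolution $T$ and a speed $W>0$.

Let $x$ be the coordinate along the axis and $r$ the distance to it. We write $z=(x,r)\in\Pi:=\R\times(0,\infty)$ and denote the cross-section of $T$ by $K\subset\Pi$. In the frame of the ring the velocity $V=\mathbf u+We_x$ is steady and has a Stokes stream function $v$:
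\[
V=\frac{v_r}{r}\,e_x-\frac{v_x}{r}\,e_r .
\]
By Bernoulli's law, $|V|$ equals a constant $q$ on $\p T$. We arrive at the free boundary problem
\begin{equation}\label{eq:main}
\begin{cases}
Lv:=\dvg\left(r^{-1}\nabla v\right)=0 & \text{in } \Omega:=\Pi\setminus K,\\
v=0,\quad |\nabla v|=qr & \text{on } \p K,\\
V \text{ is smooth across } \{r=0\},\quad V\to We_x &\text{as } |z|\to\infty .
\end{cases}
\end{equation}
Here $K$ is a compact set bounded by a smooth Jordan curve, with outer normal $n$ and curvature $\kappa$, and $v$ is smooth up to $\p K$. The circulation of the ring is $\Gamma=q\,\cH^1(\p K)$. Setting $V=0$ in $T$ turns a solution into a steady vortex sheet for the Euler equations in $\R^3$.

The problem goes back to Hicks \cite{hicks}, who treated thin rings by asymptotic expansion and computed their speed. Its planar analogue was solved explicitly by Pocklington \cite{pock}, and there is now a global continuation theory for planar hollow vortices \cite{cww}. Both rest on conformal mapping. For rings whose vorticity is distributed over the core, the perturbative constructions of Fraenkel \cite{fraenkel} and Norbury \cite{norbury} were followed by a global variational theory, due to Fraenkel and Berger \cite{fb}, Ni \cite{ni}, Friedman and Turkington \cite{ft}, and Ambrosetti and Struwe \cite{as}, among others. That theory does not cover vortex sheets.

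The first existence proof for \eqref{eq:main} is recent. Meyer and Seis \cite{ms} used the implicit function theorem to construct rings whose cross-section is close to a small disc, with or without surface tension. Surface tension $\tau>0$ replaces the condition $|\nabla v|=qr$ by
\begin{equation}\label{eq:cap}
|V|^2-2\tau\cM=\text{constant on }\p K,\qquad \cM:=\kappa+\frac{n\cdot e_r}{r},
\end{equation}
and we then speak of a \emph{bubble ring}. Following Han and Seis \cite{hs}, we define its Weber number by
\[
\We=\frac{\sqrt{2\pi}\,\Gamma^2}{\tau |K|^{1/2}},\qquad \Gamma=\int_{\p K}|V|,
\]
and we call a ring with convex, symmetric cross-section \emph{thick} if $\int_{\p K}\cM\le0$. They proved that there are no thick rings at low Weber numbers, and posed existence at high Weber numbers as an open problem. To our knowledge no thick ring has been constructed, even in the case $\We=\infty$ of Hicks.

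\begin{question}
For which $q$ and $W$ is there a hollow vortex ring? Are there thick rings, with or without surface tension?
\end{question}

We answer both parts.

\begin{theorem}\label{main1}
Let $W,q,\Gamma>0$. Problem \eqref{eq:main} has a solution with circulation $\Gamma$ if and only if $q>W$. In that case there is a solution for which $v$ is positive in $\Omega$ and even in $x$, and $\p K$ is a real-analytic curve of positive curvature.
\end{theorem}

\begin{theorem}\label{main2}
For the rings constructed in Theorem \ref{main1}, put $a=\min_Kr$, $b=\max_Kr$, $\ell=\max_Kx$ and $\rho=\frac12\diam K$.
\begin{enumerate}
\item We have $a^2/b^2<1-W^2/q^2$. As $q/W\to1$, $\ell/b\to\infty$ and $\int_{\p K}\cM\to-\infty$.
\item As $q/W\to\infty$, $\rho/b\to0$, translates of $K/\rho$ converge to the unit disc in the Hausdorff distance, and Hicks's formula holds:
\[
W=\frac{\Gamma}{4\pi b}\left(\log\frac{8b}{\rho}-\frac12+o(1)\right).
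\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main3}
Fix one of the rings constructed in Theorem \ref{main1}. For every $\We\in(0,\infty)$ outside a set of finite Lebesgue measure, there is a bubble ring with Weber number $\We$ whose cross-section is smooth, symmetric in $x$ and of positive curvature. These cross-sections converge to $K$ in $C^3$ as $\We\to\infty$. If $q/W$ is close enough to $1$, all of these bubble rings are thick.
\end{theorem}

The exceptional set in Theorem \ref{main3} comes from resonance with short capillary waves. Resonant Weber numbers are also excluded in \cite{ms}. We do not know whether the exceptional set can be taken bounded. Nor do we prove uniqueness in Theorem \ref{main1}, or continuous dependence on $q$.

Our starting point is the approach of Kriventsov and Weiss \cite{kw} to periodic gravity waves. They smooth the indicator function in the Alt-Caffarelli energy \cite{ac}, find a Steiner symmetric mountain pass point of Morse index at most one, and pass to the limit with a sharp gradient bound. The index then rules out unwanted limits, which for them are flat flows. Mountain pass arguments for regularized Bernoulli problems also appear in \cite{jp,lww}. For \eqref{eq:main}, the uniform stream is a local minimizer of the energy, and a long annular cavity has negative energy once $q>W$. So the same geometry is present.

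The unwanted limits here are systems of several rings, possibly infinitely many, and cavities that have collapsed to slits. To exclude the former, we give the transition layer the width $\e r^2$ in the variable $v$, instead of $\e$. The regularized equation is then invariant under dilations, so it has an exact Jacobi field. The index bound leaves this field at most two nodal domains, and this makes the cavity connected.

To exclude slits and prove regularity, we compare two bounds for the limiting vorticity measure. It is at least $q$ times the perimeter measure of the cavity, and its mass on a convex set is at most $q$ times the perimeter of that set. Hence some piece of the cavity is convex, and a blow-up argument shows that this piece is isolated. By connectedness it is the whole cavity. In particular, we do not need the compactness theorem for variational solutions that is invoked in \cite{kw}.

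Section \ref{s:prelim} introduces the functional. Sections \ref{s:energy} and \ref{s:mp} produce its critical points, and Section \ref{s:lip} contains the estimates that are uniform in $\e$. We take the limit in Section \ref{s:limit} and finish the proof of Theorem \ref{main1} in Section \ref{s:reg}. Theorems \ref{main2} and \ref{main3} are proved in Sections \ref{s:shape} and \ref{s:cap}.

\section{Preliminaries}\label{s:prelim}

We begin with the necessity of $q>W$. The convexity statement below is a form of Brillouin's principle for cavity flows; see \cite{bz}.

\begin{lemma}[Necessary conditions]\label{lem:nec}
For any solution of \eqref{eq:main}, the mean of $V\cdot e_x$ over a sphere in $\R^3$ enclosing $T$ is $W$. Moreover $q>W$, and $\p_n|V|=-q\kappa<0$ on $\p K$.
\end{lemma}

\begin{proof}
The Cartesian components of $V$ are harmonic outside $T$. In the expansion of $V-We_x$ at infinity, the term of order $|z|^{-1}$ vanishes because $\dvg V=0$. This proves the first claim.

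The function $|V|^2$ is subharmonic. If $q\le W$, then $|V|\le W$, and the first claim gives $V\equiv We_x$. This field is not tangent to $\p T$, so $q>W$. Hopf's lemma now gives $\p_n|V|<0$ on $\p K$. Extend $n$ near $\p K$ as $\pm\nabla v/|\nabla v|$. Then $Lv=0$ reads $\dvg(|V|n)=0$, that is, $\p_n|V|=-q\kappa$ on $\p K$.
\end{proof}

Replacing $v$ by $\alpha v(\cdot/\lambda)$ multiplies $W$ and $q$ by $\alpha/\lambda^2$, and $\Gamma$ by $\alpha/\lambda$. It therefore suffices to find one ring for each ratio $q/W$. From now on $W=1<q$, and we look for $v$ in the form
\[
v=U-\psi,\qquad U:=1+\tfrac12r^2,\qquad \psi\in H,
\]
where $H$ is the completion of $C_c^\infty(\Pi)$ in the norm $\|\psi\|^2=\int_\Pi|\nabla\psi|^2/r$. Note that $LU=0$.

We recall some standard facts about $H$. As in \cite{ni}, regard $f=\psi/r^2$ as a function on $\R^5=\R\times\R^4$, with $r$ the radial variable of $\R^4$. Then
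\[
\|\psi\|^2=\int_\Pi r^3|\nabla f|^2,\qquad L\psi=r\Delta_5f,
\]
and $H$ is identified with the axisymmetric part of $\dot W^{1,2}(\R^5)$. For $h=\psi/\sqrt r$ we have $\|\psi\|^2=\int(|\nabla h|^2+\frac34h^2/r^2)$. The Sobolev inequality of the hyperbolic plane and the Cauchy-Schwarz inequality give, respectively,
\begin{equation}\label{eq:sob}
\int_\Pi|\psi|^pr^{-2-p/2}\le C_p\|\psi\|^p\quad(2\le p<\infty),\qquad
\psi(x,r)^2\le\frac{r^2}2\int_0^r\frac{\psi_r(x,s)^2}{s}\,ds .
\end{equation}
We write $N(\psi)=(\int\psi^2/r^3)^{1/2}$, so that $N(\psi)\le C\|\psi\|$. Let $\cC\subset H$ be the closed convex cone of nonnegative functions that are even in $x$ and nonincreasing in $|x|$.

Formally, \eqref{eq:main} is the Euler-Lagrange equation of
\[
E[\psi]=\|\psi\|^2-q^2\int_{\{\psi\ge U\}}r .
\]
Choose a smooth $\cB:\R\to[0,1]$ with $\cB=0$ on $(-\infty,0]$, $\cB=1$ on $[1,\infty)$ and $\cB'>0$ on $(0,1)$. For $0<\e\le\frac14$ put $\cB_\e=\cB(\cdot/\e)$, $\beta=\frac12\cB'$ and $\beta_\e=\frac12\cB_\e'$. For $\sigma\in[q^2,q^2+1]$ we define
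\[
E_{\e,\sigma}[\psi]=\|\psi\|^2-\sigma G_\e[\psi],\qquad G_\e[\psi]=\int_\Pi r\,(1-\cB_\e(g)),\qquad g:=\frac{U-\psi}{r^2}.
\]
Where $g\le\e$ we have $\psi\ge1+r^2/4$. Hence the integrand of $G_\e$ vanishes outside $\Sigma(\psi):=\{\psi>U/2\}$.

\begin{lemma}[The volume term]\label{lem:G}
\begin{enumerate}
\item For every $j\in\R$, $\int_{\Sigma(\psi)}r^j$ is bounded on bounded subsets of $H$. Also $G_\e[\psi]\le C\|\psi\|^4$, with $C$ independent of $\e$.
\item If $\psi\in\cC$, then $\Sigma(\psi)\subset\{|x|\le\|\psi\|^2\}$ up to a null set.
\item $G_\e$ is of class $C^2$, and $G_\e$, $G_\e'$, $G_\e''$ are Lipschitz on bounded subsets of $H$. On such sets $G_\e$ is also Lipschitz with respect to $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p\ge2$ and $0\le j+2+p/2\le2p$, then $r^jU^{-p}\le Cr^{-2-p/2}$. By \eqref{eq:sob},
\[
\int_{\Sigma(\psi)}r^j\le\int r^j(2|\psi|/U)^p\le C\|\psi\|^p.
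\]
Every large $p$ is admissible, and $p=4$ is admissible for $j=1$. This proves (1).

If $\psi\in\cC$ and $(x,r)\in\Sigma(\psi)$, then $\frac12|x|U^2\le\int_\R\psi(\cdot,r)^2\le\frac12r^2\|\psi\|^2$ by \eqref{eq:sob}. Since $U\ge r$, (2) follows.

The $k$-th derivative of the integrand of $G_\e$ with respect to $\psi$ is bounded by $C_\e r^{1-2k}1_{\Sigma(\psi)}$. By (1), \eqref{eq:sob} and H\"older's inequality, the associated $k$-linear forms on $H$ are bounded for $k=1,2,3$, uniformly for $\psi$ in a bounded set. Taylor's formula gives the first part of (3). The second follows from
\begin{equation}\label{eq:Gprime}
|G_\e'[\psi]\varphi|\le C_\e\int_{\Sigma(\psi)}\frac{|\varphi|}r\le C_\e\Big(\int_{\Sigma(\psi)}r\Big)^{1/2}N(\varphi).
\end{equation}
\end{proof}

A critical point $\psi$ of $E_{\e,\sigma}$ solves
\begin{equation}\label{eq:EL}
Lv=-L\psi=\frac{\sigma}{r}\beta_\e(g)=:\mu_\e,\qquad\text{equivalently}\qquad r^2\Delta_5g=\sigma\beta_\e(g).
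\end{equation}
Its second variation is $2Q_\e$, where
\[
Q_\e(\varphi)=\|\varphi\|^2+\sigma\int_\Pi\beta_\e'(g)\frac{\varphi^2}{r^3}.
\]
The \emph{Morse index} of a quadratic form is the largest dimension of a subspace on which it is negative definite. The index of $\psi$ is that of $Q_\e$.

\begin{lemma}[Critical points]\label{lem:crit}
Let $\psi$ be a critical point of $E_{\e,\sigma}$. Then $\{g\le\e\}$ is a compact subset of $\Pi$, and $g\ge0$. The function $f=\psi/r^2$ is smooth on $\R^5$, with $D^kf=O(|z|^{-3-k})$ at infinity. Finally,
\begin{equation}\label{eq:poho}
3E_{\e,\sigma}[\psi]=4\int_\Pi\mu_\e .
\end{equation}
\end{lemma}

\begin{proof}
On $\{g\le\e\}$ we have $f\ge r^{-2}+\frac14$. Hence $-\Delta_5f=\sigma r^{-2}\beta_\e(g)$ is a bounded function times $f$. Since $f\in L^{10/3}(\R^5)$, local elliptic estimates show that $f$ is continuous and tends to $0$ at infinity. The same inequality then shows that $\{g\le\e\}$ is compact in $\Pi$. So $f$ is smooth, and it is harmonic near infinity, which gives the decay. On the relatively compact set $\{g<0\}$ we have $\Delta_5g=0$, so this set is empty.

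The curve $\psi_t=t^2\psi(\cdot/t)$ is differentiable in $H$, and a change of variables gives
\[
E_{\e,\sigma}[\psi_t]=t^3\Big(\|\psi\|^2-\sigma\int r\big(1-\cB_\e(g+(t^{-2}-1)r^{-2})\big)\Big).
\]
The derivative at $t=1$ vanishes, and this is \eqref{eq:poho}.
\end{proof}

\section{The energy landscape}\label{s:energy}

In this section we check the mountain pass geometry, uniformly in $\e$, and reduce to paths in $\cC$. Until Section \ref{s:shape}, constants may depend on $q$.

\begin{lemma}[Long cavities]\label{lem:long}
There is $\psi_1\in\cC$ with $E_{\e,\sigma}[\psi_1]<0$ for all $\e$ and $\sigma$.
\end{lemma}

\begin{proof}
Since $E_{\e,\sigma}\le E$, it is enough to have $E[\psi_1]<0$. Let $h(s)$ be continuous and piecewise linear, equal to $2s$ on $[0,1]$ and to $1+s$ on $[1,S]$, decreasing linearly to $0$ at $S+(1+S)^2$, and zero afterwards. In the variable $s=r^2/2$, the energy of $h(r^2/2)$ per unit length in $x$ is
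\[
\int_0^\infty h'(s)^2\,ds-q^2(S-1)=5-(q^2-1)(S-1).
\]
Fix $S$ so that this is negative. Then $\psi_1=\min\{1,(l+1-|x|)_+\}\,h(r^2/2)$ works for large $l$, because the contribution of $\{|x|>l\}$ does not depend on $l$.
\end{proof}

Let $\mathcal P$ be the set of continuous paths $p:[0,1]\to H$ from $0$ to $\psi_1$, and put
\[
m_\e(\sigma)=\inf_{p\in\mathcal P}\max_tE_{\e,\sigma}[p(t)].
\]
This is nonincreasing in $\sigma$. By Lemma \ref{lem:G}, $\|\psi\|^2-C\|\psi\|^4\le E_{\e,\sigma}[\psi]\le\|\psi\|^2$. Consequently
\begin{equation}\label{eq:level}
0<c_0\le m_\e(\sigma)\le\|\psi_1\|^2
\end{equation}
with $c_0$ independent of $\e$ and $\sigma$.

\begin{lemma}[Symmetric paths]\label{lem:sym}
The value $m_\e(\sigma)$ does not change if the paths are required to lie in $\cC$.
\end{lemma}

\begin{proof}
Let $\psi^*\in\cC$ be the Steiner rearrangement of $\psi_+$ in the variable $x$. Then $\|\psi^*\|\le\|\psi\|$, $G_\e[\psi^*]=G_\e[\psi]$ and $N(\psi^*-\varphi^*)\le N(\psi-\varphi)$. These are the usual rearrangement inequalities \cite{kawohl}, applied in $\R^5$.

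Given $p\in\mathcal P$ and a partition $(t_i)$ of $[0,1]$, consider the polygonal path through the points $p(t_i)^*$. It belongs to $\mathcal P$ and lies in $\cC$. On each of its segments, $\|\cdot\|^2$ is largest at an endpoint, and the oscillation of $G_\e$ is at most $CN(p(t_{i+1})-p(t_i))$ by Lemma \ref{lem:G}(3). For a fine partition, the maximal energy on the new path therefore exceeds that on $p$ by as little as we wish.
\end{proof}

\section{Mountain pass solutions}\label{s:mp}

We do not know whether Palais-Smale sequences of $E_{\e,\sigma}$ are bounded. We therefore use Struwe's monotonicity method, as in \cite{as,jeanjean}, together with a version of the second-order mountain pass lemma of Fang and Ghoussoub \cite{fg}. We prove the version we need, in which only the top of the path is assumed bounded and the almost critical point lies on the path.

\begin{lemma}[Almost critical points]\label{lem:abstract}
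Let $\Phi=E_{\e,\sigma}$ and $m=m_\e(\sigma)$. For all $M>0$ and $\eta\in(0,1)$ there is $\delta>0$ with the following property. Suppose that $p\in\mathcal P$ satisfies $\Phi\circ p\le m+\delta$, and that $\|p(t)\|\le M$ whenever $\Phi(p(t))\ge m$. Then some point $u$ of the path satisfies $\Phi(u)\ge m$ and
\begin{enumerate}
\item $\|\Phi'(u)\|<\eta$;
\item there is no two-dimensional subspace on which $\Phi''(u)\le-\eta\|\cdot\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ be a Lipschitz constant for $\Phi,\Phi',\Phi''$ on $B_{M+1}(0)$. Put
\[
s_0=\frac{\eta}{4\Lambda},\qquad s_1=\frac{\eta s_0^2}{8\Lambda},\qquad\delta=\frac{\eta s_1^2}{32}.
\]
Suppose the conclusion fails, and let $u$ be a point of the path with $\Phi(u)\ge m$. If (1) fails at $u$, let $D$ consist of the unit vector in the direction $-\nabla\Phi(u)$. Otherwise (2) fails on some plane, and we let $D$ be the set of unit vectors $e$ in that plane with $\Phi'(u)e\le0$. In both cases $D$ is connected.

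For each $w\in B_{s_1}(u)$ there is $e\in D$ with
\begin{equation}\label{eq:descent}
\Phi(w+se)\le\Phi(w)-\eta s^2/4\qquad\text{for }0\le s\le s_0,
\end{equation}
and for $w=u$ every $e\in D$ has this property. Indeed, in the first case $\Phi'e\le-\eta/2$ on $B_{2s_0}(u)$. In the second case $\Phi''[e,e]\le-\eta/2$ on that ball, and $D$ contains two opposite vectors, one of which has $\Phi'(w)e\le0$.

It follows that $u+s_0D$ lies in a single component $\mathcal O(u)$ of the open set $\{\Phi<m\}$. Let $w\in B_{s_1}(u)$ have $\Phi(w)<m$, and take $e$ as in \eqref{eq:descent}. The segments from $w$ to $w+s_0e$ and from there to $u+s_0e$ lie in $\{\Phi<m\}$, because $\Lambda s_1<\eta s_0^2/4$. Hence
\begin{equation}\label{eq:comp}
B_{s_1}(u)\cap\{\Phi<m\}\subset\mathcal O(u).
\end{equation}
By \eqref{eq:descent}, the left side contains $u+\frac12s_1D$.

For points $u$ of the path with $\Phi(u)<m$, let $\mathcal O(u)$ be the component containing $u$. By \eqref{eq:comp} and the sentence after it, $t\mapsto\mathcal O(p(t))$ is locally constant. So $0$ and $\psi_1$ can be joined within $\{\Phi<m\}$, which contradicts the definition of $m$.
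\end{proof}

\begin{lemma}[Mountain pass]\label{lem:mp}
For each $\e$ there are $\sigma_\e\in(q^2,q^2+\e)$ and a critical point $\psi_\e\in\cC$ of $E_{\e,\sigma_\e}$ with energy $m_\e(\sigma_\e)$ and Morse index at most $1$.
\end{lemma}

\begin{proof}
Choose $\sigma=\sigma_\e$ in this interval at which the monotone function $m_\e$ is differentiable, and let $\sigma_j\nearrow\sigma$. By Lemma \ref{lem:sym} there are paths $p_j$ in $\cC$ on which
\[
E_{\e,\sigma}\le E_{\e,\sigma_j}\le m_\e(\sigma_j)+\sigma-\sigma_j .
\]
The right side tends to $m_\e(\sigma)$. At a point of $p_j$ where $E_{\e,\sigma}\ge m_\e(\sigma)$, we have for large $j$
\[
G_\e=\frac{E_{\e,\sigma_j}-E_{\e,\sigma}}{\sigma-\sigma_j}\le|m_\e'(\sigma)|+2,
\]
so these points are bounded in $H$ uniformly in $j$. Lemma \ref{lem:abstract} gives a bounded sequence $u_j\in\cC$ with energy tending to $m_\e(\sigma)$, satisfying (1) and (2) with $\eta=\eta_j\to0$. We may assume $u_j\rightharpoonup\psi_\e\in\cC$.

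By Lemma \ref{lem:G}(1) and (2), $\sup_j\int_{\Sigma(u_j)\setminus R}r$ is as small as we like if $R\subset\Pi$ is a large compact rectangle. On $R$ the sequence converges in $L^2$. Splitting the integral in \eqref{eq:Gprime} accordingly, we find $G_\e'[u_j](u_j-\psi_\e)\to0$. Together with (1), this gives $\langle u_j,u_j-\psi_\e\rangle\to0$, so the convergence is strong. The limit is a critical point, and (2) and the continuity of the second derivative give the index bound.
\end{proof}

We write $v_\e,g_\e,V_\e,\mu_\e$ for the quantities associated with $\psi_\e$, and $\chi_\e=\cB_\e(g_\e)$.

\section{Lipschitz bounds and confinement}\label{s:lip}

The next estimate is an asymptotic form of Modica's inequality \cite{modica}. It plays the role of the Bernstein inequality in \cite{kw}.

\begin{lemma}[Sharp gradient bound]\label{lem:grad}
As $\e\to0$, we have $|V_\e|^2\le\sigma_\e\chi_\e+o(1)$ uniformly in $\Pi$.
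\end{lemma}

\begin{proof}
Regard $P_\e=|V_\e|^2-\sigma_\e\chi_\e$ as a smooth function on $\R^3$. It tends to $1-\sigma_\e<0$ at infinity. It is subharmonic outside the compact set $\{g_\e\le\e\}$, since there $\chi_\e=1$ and $V_\e$ is free of divergence and curl. Suppose that $\sup P_\e\ge c>0$ along a sequence $\e\to0$. By the strong maximum principle, the supremum is attained at a point $z_\e=(x_\e,r_\e)$ with $g_\e(z_\e)\le\e$.

Put $w_\e(y)=g_\e(z_\e+\e r_\e y)/\e$. Then $w_\e\ge0$, $w_\e(0)\le1$, and \eqref{eq:EL} gives
\[
(1+\e y_2)^2\Delta w_\e+3\e(1+\e y_2)\p_2w_\e=\sigma_\e\beta(w_\e),\qquad
|V_\e|=|(1+\e y_2)\nabla w_\e+2\e w_\e e_2| .
\]
By the Harnack inequality and Schauder estimates, a subsequence converges in $C^2_{\rm loc}(\R^2)$ to a solution $w\ge0$ of $\Delta w=q^2\beta(w)$. The function $P=|\nabla w|^2-q^2\cB(w)$ attains a maximum $P(0)\ge c$ at the origin. Direct computation gives
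\[
\nabla P=2(D^2w-\Delta w\,I)\nabla w,\qquad\Delta P=-4\det D^2w=-4\det(D^2w-\Delta w\,I).
\]
Near a maximum point of $P$ we have $\nabla w\ne0$, and hence $|\Delta P|\le C|\nabla P|$. The strong maximum principle shows that $P$ is constant. Thus $|\nabla w|^2\ge c$ everywhere. This fails at a minimum point of $w+\frac12\sqrt{c(1+|y|^2)}$.
\end{proof}

\begin{lemma}[Confinement]\label{lem:conf}
For small $\e$ we have $c\le\int\mu_\e\le C$ and $\|\psi_\e\|\le C$, and the sets $\{g_\e\le\e\}$ lie in a fixed compact rectangle $R\subset\Pi$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:poho} and \eqref{eq:level}. By Lemma \ref{lem:grad}, $|\nabla\psi_\e|\le Cr$, and so $\psi_\e\le Cr^2$. On $\{g_\e\le\e\}$ we have $\psi_\e\ge1+r^2/4$, and therefore $r\ge c$ there.

Let $b_\e$ be the largest value of $r$ on this set. Around a point where it is attained, $\psi_\e\ge b_\e^2/8$ on a disc of radius $cb_\e$. Testing \eqref{eq:EL} with $\psi_\e\le U$, we get
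\[
cb_\e^3\le N(\psi_\e)^2\le C\|\psi_\e\|^2=C\int\psi_\e\mu_\e\le C(1+b_\e^2).
\]
Hence $b_\e$ and $\|\psi_\e\|$ are bounded. Lemma \ref{lem:G}(2) then bounds $|x|$.
\end{proof}

\section{Existence of a connected limit}\label{s:limit}

We use the index through a nodal count in the manner of Courant.

\begin{lemma}[Null planes]\label{lem:null}
Let $Q$ be a bounded quadratic form of index at most $1$ on a Hilbert space. Then every two-dimensional subspace on which $Q$ vanishes contains a nonzero element of the kernel of $Q$.
\end{lemma}

\begin{proof}
Write $Q(w)=\langle Sw,w\rangle$ with $S$ self-adjoint. Suppose that $S$ is injective on such a subspace. For small $t>0$ and all $w\neq0$ in it,
\[
Q(w-tSw)=-2t\|Sw\|^2+t^2Q(Sw)<0,
\]
so the index is at least $2$.
\end{proof}

\begin{lemma}[The dilation field]\label{lem:nodal}
Let $h(r)=g_\e(0,r)$. If $r_1<r_2<r_3$ and $h(r_3)<\frac12$, then $h(r_2)\le\max\{h(r_1),h(r_3)\}$.
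\end{lemma}

\begin{proof}
The equation $r^2\Delta_5g=\sigma\beta_\e(g)$ is invariant under dilations. Hence the function
\[
\varphi=r^2z\cdot\nabla g_\e=-2-r^2z\cdot\nabla(\psi_\e/r^2),
\]
which is even in $x$, solves the linearized equation $L\varphi=\sigma_\e r^{-3}\beta_\e'(g_\e)\varphi$. By Lemma \ref{lem:crit}, $\varphi<-1$ outside a compact rectangle in $\Pi$. So one nodal domain of $\varphi$ is unbounded and negative, and all others are relatively compact in $\Pi$.

Suppose there were two others, $D_1$ and $D_2$. Testing the linearized equation shows that $Q_\e$ vanishes on the span of $\varphi1_{D_1}$ and $\varphi1_{D_2}$. Elements of this span have compact support, so by unique continuation none but $0$ lies in the kernel of $Q_\e$. This contradicts Lemma \ref{lem:null}. Thus $\varphi$ has at most two nodal domains.

Now suppose the assertion fails. Since $h\to\frac12$ at infinity and $\varphi(0,r)=r^3h'(r)$, there are $s_1<s_2<s_3$ at which $\varphi(0,\cdot)$ has the signs $+,-,+$. Both $\{\varphi>0\}$ and $\{\varphi<0\}$ are then connected. Join $(0,s_1)$ to $(0,s_3)$ within $\{\varphi>0\}$. By evenness we can do so in $\{x\ge0\}$. This path and its mirror image form a closed curve that winds once around $(0,s_2)$. So $(0,s_2)$ cannot belong to the unbounded nodal domain, a contradiction.
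\end{proof}

\begin{lemma}[The limit]\label{lem:limit}
Along a sequence $\e\to0$, $\psi_\e\to\psi$ in $H$ and locally uniformly. The function $v=U-\psi$ is nonnegative, even in $x$ and nondecreasing in $|x|$, and it has the following properties.
\begin{enumerate}
\item $|\nabla v|\le qr$, and $K:=\{v=0\}$ is a nonempty, compact, connected subset of $\Pi$.
\item $\mu_\e$ converges weakly to the measure $\mu=Lv$, which is supported in $K$.
\item $1-\chi_\e\to1_F$ in $L^1$ for a set $F\subset K$ of finite perimeter, and $q|D1_F|\le\mu$.
\item For all $\xi\in C_c^\infty(\Pi)$,
\[
\int\frac1r\left(|\nabla v|^2\xi_x-2v_x\nabla v\cdot\nabla\xi\right)=q^2\int_Fr\xi_x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Section \ref{s:lip} we may assume that $\psi_\e\to\psi$ weakly in $H$ and locally uniformly in $\overline\Pi$, and that $\mu_\e\rightharpoonup\mu=Lv$. The measure $\mu$ is nonzero and supported in $R$, and $|\nabla v|\le qr$. Near a point where $v>0$ we have $\mu_\e=0$ and $\chi_\e=1$ for small $\e$. This gives (2) and $K\ne\emptyset$.

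Since $v=1$ on the axis, the strong maximum principle in $\Pi\setminus R$ shows that $K\subset R$. By Lemma \ref{lem:nodal}, $K\cap\{x=0\}$ is an interval. By monotonicity, each point of $K$ is joined to this interval by a segment in $K$. This proves (1). The convergence in $H$ is strong, because $\|\psi_\e\|^2=\int\psi_\e\mu_\e$ and $\langle\psi_\e,\psi\rangle=\int\psi\mu_\e$ have the same limit.

For (3) we adapt the Modica-Mortola estimate. Fix $\delta>0$. On $\{g_\e\le\e\}$, Lemma \ref{lem:grad} gives
\[
r|\nabla g_\e|\le|V_\e|+2\e\le\sqrt{\sigma_\e(\chi_\e+\delta)}
\]
for small $\e$. Therefore, in all of $\Pi$,
\begin{equation}\label{eq:mm}
\sqrt{\sigma_\e}\,\big|\nabla\sqrt{\chi_\e+\delta}\big|=\frac{\sqrt{\sigma_\e}\,\beta_\e(g_\e)|\nabla g_\e|}{\sqrt{\chi_\e+\delta}}\le\mu_\e .
\end{equation}
So $1-\chi_\e$ is bounded in $BV$, and a subsequence converges in $L^1$. For fixed $t\in(0,\frac12)$ we have $\mu_\e\ge c_t/\e$ on $\{t\le\chi_\e\le1-t\}$, so this set has measure $O(\e)$. Hence the limit is the indicator function of a set $F\subset K$. Lower semicontinuity in \eqref{eq:mm} gives $q(\sqrt{1+\delta}-\sqrt\delta)|D1_F|\le\mu$, and we let $\delta\to0$.

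Finally, $2\mu_\e\p_xv_\e=\sigma_\e r\p_x\chi_\e$. Multiplying \eqref{eq:EL} by $2\xi\p_xv_\e$ and integrating by parts gives the identity in (4) for $v_\e$, with right side $\sigma_\e\int r(1-\chi_\e)\xi_x$. We pass to the limit using the strong convergence.
\end{proof}

\section{Regularity of the cavity surface}\label{s:reg}

Let $v,K,F,\mu$ be as in Lemma \ref{lem:limit}. Given points $z_j\to z_0=(x_0,r_0)$ of $K$ and scales $d_j\to0$, we call any locally uniform limit $w$ of
\[
y\mapsto\frac{v(z_j+d_jy)}{qr_0d_j}
\]
a \emph{blow-up}. Blow-ups exist along subsequences. They are nonnegative, $1$-Lipschitz, subharmonic, and harmonic where positive.

\begin{lemma}[No collapse]\label{lem:nocollapse}
The set $F$ has positive measure.
\end{lemma}

\begin{proof}
If $K\not\subset\{x=0\}$, let $z_0$ maximize $x$ over $K$ and put $\nu=(1,0)$. Otherwise let $z_0$ maximize $r$ over $K$ and put $\nu=(0,1)$. Let $w$ be a blow-up with $z_j=z_0$. We claim that for some $\theta>0$,
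\begin{equation}\label{eq:linear}
w(y)=\theta\,y\cdot\nu\quad\text{when }y\cdot\nu\ge0 .
\end{equation}
This is the usual linear expansion at a touching ball (see \cite[Chapter 11]{cs}), and the proof is short. The function $g=v/r^2$ is positive, harmonic and Lipschitz in a small ball $B\subset\R^5$ with inner normal $\nu$ at $z_0\in\p B$, and $g(z_0)=0$. By the Poisson formula, $g(z)/\dist(z,\p B)$ equals $\int_{\p B}g(\zeta)|z-\zeta|^{-5}$ times a positive function that is continuous on $\overline B$. The quotient is bounded along the normal, so by Fatou's lemma the integral is finite at $z=z_0$. By dominated convergence the quotient has a positive, finite nontangential limit at $z_0$. This proves \eqref{eq:linear}.

If $K\subset\{x=0\}$, then $w$ is harmonic off the ray $\{y_1=0,\ y_2\le0\}$ and vanishes at $(1,0)$. The strong maximum principle gives $w\equiv0$, contradicting \eqref{eq:linear}.

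So $x_0>0$. Then $w$ is nondecreasing in $y_1$, and \eqref{eq:linear} gives $w=\theta(y_1)_+$. The rescaled gradients are locally bounded, and they converge in $L^2_{\rm loc}$. In $\{y_1>0\}$ this follows from interior estimates, and in $\{y_1<0\}$ from the Caccioppoli inequality for nonnegative subsolutions. If $|F|=0$, we can therefore rescale Lemma \ref{lem:limit}(4) and obtain $\theta^2\int_{\{y_1>0\}}\p_1\xi=0$ for all $\xi\in C_c^\infty(\R^2)$. This is false.
\end{proof}

\begin{lemma}[A convex piece]\label{lem:convex}
There is a compact convex set $D\subset K$ with nonempty interior such that $\mu\ge q\,\cH^1\lfloor\p D$.
\end{lemma}

\begin{proof}
The essential boundary of a bounded planar set of finite perimeter is, up to an $\cH^1$-null set, a countable union of rectifiable Jordan curves \cite{acmm}. By Lemmas \ref{lem:nocollapse} and \ref{lem:limit}(3), there is thus a Jordan curve $\gamma$ with $\mu\ge q\,\cH^1\lfloor\gamma$. In particular $\gamma\subset K$.

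Let $D$ be the convex hull of $\gamma$. Test $Lv=\mu$ with $(1-\dist(\cdot,D)/\delta)_+$, use $|\nabla v|\le qr$, and let $\delta\to0$. This gives
\[
q\,\cH^1(\gamma)\le\mu(D)\le q\,\cH^1(\p D).
\]
A nonconvex Jordan curve is strictly longer than the boundary of its convex hull, so $\gamma=\p D$. As $Lv\ge0$ and $v=0$ on $\p D$, the maximum principle gives $v=0$ in $D$.
\end{proof}

\begin{lemma}[Blow-up limits]\label{lem:blowup}
Let $w$ be a blow-up that vanishes on a closed convex cone $Z\neq\R^2$ with vertex $0$ and nonempty interior. Suppose that $\Delta w\ge\cH^1\lfloor\p Z$. Then $Z$ is a half-plane and $w=\dist(\cdot,Z)$.
\end{lemma}

\begin{proof}
Let $y_0\ne0$ lie on a boundary ray of $Z$ with outer normal $\nu$. In a small half-disc outside $Z$ centered at $y_0$, the function $y\cdot\nu-w$ is nonnegative and superharmonic. If it is not identically zero, Hopf's barrier gives $w\le(1-c)(y\cdot\nu)_+$ near $y_0$ for some $c>0$. For small $s$, the mean of $w$ over $\p B_s(y_0)$ is then at most $(1-c)s/\pi$. But this mean equals
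\[
\int_0^s\frac{\Delta w(B_t(y_0))}{2\pi t}\,dt\ge\frac s\pi .
\]
Hence $w=y\cdot\nu$ in the half-disc. Since $w$ is analytic where it is positive, $w=y\cdot\nu$ on all of $\{y\cdot\nu>0\}$.

We apply this to both boundary rays. The two half-planes overlap, because $Z$ has interior points. So the two normals coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{lem:nec} and scaling, it remains to show that $(K,v)$ solves \eqref{eq:main} and that $\p K$ is analytic.

Let $D$ be as in Lemma \ref{lem:convex}. A blow-up at a fixed point of $\p D$ satisfies the hypotheses of Lemma \ref{lem:blowup}, with $Z$ the tangent cone of $D$. So all tangent cones are half-planes, and $\p D$ is $C^1$.

Next take points $z_j'\notin D$ with $d_j=\dist(z_j',D)\to0$, and blow up at their nearest points $z_j\in\p D$ with the scales $d_j$. Since $\p D$ is $C^1$, the rescaled sets converge along a subsequence to a half-plane, and Lemma \ref{lem:blowup} applies again. We conclude that
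\begin{equation}\label{eq:asym}
v(z)=(qr+o(1))\dist(z,D)\qquad\text{as }\dist(z,D)\to0 .
\end{equation}
In particular $D$ is relatively open in $K$. Since $K$ is connected, $K=D$.

The function $u=v/\sqrt r$ solves $\Delta u=\frac34u/r^2$ in $\{u>0\}$. By \eqref{eq:asym}, it satisfies $|\nabla u|=q\sqrt r$ on $\p K$ in the viscosity sense. De Silva \cite{desilva} proved that a Lipschitz free boundary of a viscosity solution of the one-phase problem is $C^{1,\alpha}$, provided the right side of the equation is bounded and continuous and the prescribed gradient is positive and H\"older continuous. So $\p K$ is $C^{1,\alpha}$, and $v$ is $C^{1,\alpha}$ up to $\p K$ with $|\nabla v|=qr$ there. The partial hodograph transform turns this into an elliptic equation in divergence form with a conormal boundary condition and analytic data. Difference quotients and Schauder estimates give $C^{2,\alpha}$ regularity, and analyticity follows by \cite{kn}.

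Finally, $\psi/r^2\in\dot W^{1,2}(\R^5)$ is harmonic outside a compact set that misses the axis. This gives the last line of \eqref{eq:main}.
\end{proof}

\section{Thick and thin rings}\label{s:shape}

In this section constants are independent of $q$. We now know that $\mu=q\,\cH^1\lfloor\p K$, so $\mu(\Pi)=\Gamma$. By Lemmas \ref{lem:limit}(3) and \ref{lem:nocollapse}, $F=K$ up to a null set. Passing to the limit in \eqref{eq:poho} and using $\|\psi\|^2=\int U\,d\mu$, we obtain
\begin{equation}\label{eq:virial}
\frac12\int r^2\,d\mu=\frac\Gamma3+q^2\int_Kr .
\end{equation}
By symmetry and convexity, $K\cap\{x=0\}=\{0\}\times[a,b]$.

\begin{proof}[Proof of Theorem \ref{main2}(1)]
By \eqref{eq:EL}, the two sides of
\[
\int_0^\infty\frac{(\p_r\psi_\e)^2-(\p_x\psi_\e)^2}{r}\,dr=\sigma_\e\int_0^\infty r(1-\chi_\e)\,dr
\]
have the same derivative in $x$. Both tend to $0$ as $x\to\infty$, so they are equal. We take $x=0$, where $\p_x\psi_\e=0$, apply the second inequality in \eqref{eq:sob} at $r=b$, and let $\e\to0$. The result is $U(b)^2\le\frac14q^2b^2(b^2-a^2)$, or
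\begin{equation}\label{eq:hole}
\Big(1+\frac2{b^2}\Big)^2\le q^2\Big(1-\frac{a^2}{b^2}\Big).
\end{equation}
This proves the first claim.

Suppose that $\ell/b\le C$ along a sequence $q\to1$. The function $\tilde v=v(b\,\cdot)/b^2$ equals $b^{-2}$ on the axis, which tends to $0$ by \eqref{eq:hole}. Let $\tilde V$ be its velocity field. Outside the cylinder $\{|x|\le C,\ r\le1\}\subset\R^3$, the function $q-\tilde V\cdot e_x$ is nonnegative and harmonic. By Lemma \ref{lem:nec}, its mean over a fixed large sphere is $q-1$. The Harnack inequality and $|\tilde V|\le q$ give $\tilde V\to e_x$ locally uniformly outside the cylinder, and so $\tilde v(0,2)\to2$. But $\tilde v(0,1)=0$ and $|\nabla\tilde v|\le qr$ give $\tilde v(0,2)\le\frac32q$. This contradiction shows that $\ell/b\to\infty$.

By convexity $|K|\ge\ell(b-a)$. The divergence theorem now gives
\[
\int_{\p K}\cM=2\pi-\int_K\frac1{r^2}\le2\pi-\frac{\ell(b-a)}{b^2}\to-\infty. \qedhere
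\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
By \eqref{eq:virial}, $b^2\ge\frac23$. Let $z_0=(0,b)$ and $s=\frac14\min\{\rho,b\}$. Test $Lv=\mu$ with a smooth cutoff that equals $1$ on $B_s(z_0)$ and is supported in $B_{2s}(z_0)$. There $0\le v\le U\le Cb^2$, so $qs\le\mu(B_s(z_0))\le Cb$. Hence $\rho\le Cb/q$ for large $q$.

Along a subsequence, $(K-z_0)/\rho$ converges to a convex set $K_\infty$ of diameter $2$. Its perimeter converges to the perimeter $2\pi\lambda$ of $K_\infty$, where a segment is counted twice. The functions $v(z_0+\rho y)/(qb\rho)$ converge to a nonnegative $1$-Lipschitz function $w$ that vanishes on $K_\infty$ and is harmonic elsewhere, and $\Delta w$ has mass $2\pi\lambda$. Thus $w=\lambda\log|\Psi^{-1}|$, where $\Psi$ maps $\{|\zeta|>1\}$ conformally onto the complement of $K_\infty$ and fixes infinity.

The gradient bound says that $|\zeta\Psi'|\ge\lambda$, and the maximum principle for $1/\Psi'$ gives $|\Psi'|\ge\lambda$. On the other hand, the mean of $|\Psi'|$ over $\{|\zeta|=t\}$ is nonincreasing in $t$. It tends to $\lambda$ as $t\searrow1$, because the level curves of $w$ are convex and shrink to $K_\infty$. So $|\Psi'|\equiv\lambda$, and $K_\infty$ is a unit disc. In particular $\Gamma=(2\pi+o(1))q\rho$ and $|K|=(\pi+o(1))\rho^2$.

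As $|z-z'|/r\to0$, the Green function of $-L$ equals
\[
\frac{\sqrt{rr'}}{2\pi}\Big(\log\frac{8\sqrt{rr'}}{|z-z'|}-2+o(1)\Big);
\]
see \cite[\S\S161--163]{lamb}. We use it to compute $\psi=U$ at the point of $K$ that corresponds to the center of the disc, and we also evaluate \eqref{eq:virial}. Since $b\rho=o(\Gamma b)$, we obtain
\[
1+\frac{b^2}2=\frac{\Gamma b}{2\pi}\Big(\log\frac{8b}\rho-2+o(1)\Big),\qquad
\frac{3b^2}2-1=\frac{\Gamma b}{2\pi}\Big(\frac32+o(1)\Big).
\]
The sum of these two equations is Hicks's formula with $W=1$.
\end{proof}

\section{Surface tension}\label{s:cap}

We fix $q>1$ and a ring $(K,v)$ as constructed above. We first carry the index bound over to $(K,v)$, and deduce that the linearized problem can be solved if the Bernoulli constant is left free.

\subsection{Second variation and Morse index}

Let $H(\Omega)$ be the Hilbert space of restrictions to $\Omega$ of elements of $H$, and put
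\[
Q(\varphi)=\int_\Omega\frac{|\nabla\varphi|^2}r-\int_{\p K}\frac{\kappa\varphi^2}r .
\]
The kernel of $Q$ consists of the \emph{Jacobi fields}, that is, the $w\in H(\Omega)$ with $Lw=0$ in $\Omega$ and $\p_nw+\kappa w=0$ on $\p K$.

Consider a smooth family $(K_t,v_t)$ through $(K,v)$ with $v_t=0$ on $K_t$, and let $\upsilon$ be the normal velocity of $\p K_t$. At $t=0$ we have $\dot v=-qr\upsilon$ on $\p K$. By Lemma \ref{lem:nec}, the speed at the moving boundary satisfies
\begin{equation}\label{eq:linspeed}
\frac{d}{dt}\Big|_{t=0}|V_t|=\frac{\p_n\dot v}r+\upsilon\,\p_n|V|=\frac{\p_n\dot v+\kappa\dot v}{r}.
\end{equation}
If moreover $U-v_t\in H$, then
\begin{equation}\label{eq:firstvar}
\frac d{dt}E[U-v_t]=-2\int_{\Pi\setminus K_t}\dot v_t\,Lv_t+\int_{\p K_t}(|V_t|^2-q^2)\,r\upsilon .
\end{equation}
Differentiating once more, using \eqref{eq:linspeed} and integrating by parts, we see that the second derivative at $t=0$ is $2Q(\dot v)$.

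\begin{lemma}[Index of the ring]\label{lem:index}
The form $Q$ has index at most $1$.
\end{lemma}

\begin{proof}
As in \cite{kw}, we use the convergence of second inner variations. Suppose that $Q$ is negative definite on a plane $Y$. By density we may assume that $Y$ consists of restrictions of functions in $C_c^\infty(\Pi)$. Let $g=v/r^2$. Since $\nabla g\neq0$ on $\p K$, we can write each $\varphi\in Y$ in $\Omega$ as $r^2(\zeta-X\cdot\nabla g)$, where $X\in C_c^\infty(\Pi;\R^2)$ and $\zeta\in C_c^\infty(\Omega)$ depend linearly on $\varphi$. Put
\[
g^t=g\circ(\mathrm{id}+tX)^{-1}+t\zeta,
\]
and define $g_\e^t$ in the same way. Since $g>0$ on the support of $\zeta$, we have $\cB_\e(g_\e^t)=\chi_\e\circ(\mathrm{id}+tX)^{-1}$ for small $\e$ and $t$.

After a change of variables, $\p_{tt}E_{\e,\sigma_\e}[U-r^2g_\e^t]|_{t=0}$ is an integral over a fixed compact set. Its integrand is a polynomial of degree two in $(g_\e,\nabla g_\e)$ plus a multiple of $\sigma_\e(1-\chi_\e)$, with smooth coefficients independent of $\e$. By Lemma \ref{lem:limit} and $F=K$, it converges to $\p_{tt}E[U-r^2g^t]|_{t=0}=2Q(\varphi)$. As $\psi_\e$ is critical, it also equals $2Q_\e(r^2(\zeta-X\cdot\nabla g_\e))$. So $Q_\e$ has index at least $2$ for small $\e$, contradicting Lemma \ref{lem:mp}.
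\end{proof}

The next argument combines scaling identities with a nodal count, in the spirit of Frank and Lenzmann \cite{fl}.

\begin{lemma}[Transversality]\label{lem:trans}
If $w\ne0$ is a Jacobi field that is even in $x$, then $\int_{\p K}w\ne0$.
\end{lemma}

\begin{proof}
The function $\omega=w/r^2$ is harmonic in an exterior domain of $\R^5$ that contains the axis, and it is $O(|z|^{-3})$ at infinity. If $w$ had three nodal domains, its restrictions to two of them would span a plane on which $Q$ vanishes. By unique continuation this plane contains no nonzero Jacobi field, contradicting Lemmas \ref{lem:null} and \ref{lem:index}. So $w$ has at most two nodal domains.

If $h\in H(\Omega)$ is smooth up to $\p K$ and $Lh=0$, then $Q(w,h)=0$ becomes
\begin{equation}\label{eq:green}
\int_{\p K}\frac wr\,(\p_nh+\kappa h)=0 .
\end{equation}
Apply \eqref{eq:linspeed} to the dilations $e^{-2t}v(e^t\cdot)$, all of which have surface speed $q$. It shows that $\varphi=z\cdot\nabla v-2v$ satisfies $\p_n\varphi+\kappa\varphi=0$. Taking $h=\varphi+2\in H(\Omega)$ in \eqref{eq:green} gives
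\begin{equation}\label{eq:noflux}
\int_{\p K}\frac{\p_nw}r=-\int_{\p K}\frac{\kappa w}r=0 .
\end{equation}
Integrating $Lw=0$ over $\Omega$, we deduce that $\int_\R\omega(x,0)\,dx=0$. An axisymmetric harmonic function is determined by its values on the axis, so $\omega(\cdot,0)$ takes both signs. After replacing $w$ by $-w$ if necessary, there are $0<x_1<x_2$ with $\omega(x_1,0)<0<\omega(\pm x_2,0)$.

The sets $\{w>0\}$ and $\{w<0\}$ are now both connected. A path in the first one from $(-x_2,0)$ to $(x_2,0)$ separates $(x_1,0)$ from infinity in $\overline\Pi$. Hence $\{w<0\}$ is bounded, and $\omega>0$ near infinity by the strong maximum principle. It follows that the coefficient of $|z|^{-3}$ in $\omega$ is positive. So the flux $\int_{\p K}r^3\p_n\omega$ is not zero.

Finally, take $h=U-v$ in \eqref{eq:green} and use \eqref{eq:noflux}:
\[
q\int_{\p K}w=\int_{\p K}\frac{w\,\p_nU-U\p_nw}r=-\frac12\int_{\p K}r^3\p_n\omega\ne0. \qedhere
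\]
\end{proof}

\subsection{Avoiding resonance}

Small surface tension is a singular perturbation, and eigenvalues of the linearized problem cross zero infinitely often as $\tau\to0$. We handle this with an approximate solution of high order and a count of the crossings. The method was used by Malchiodi and Montenegro \cite{mm} for a different problem.

\begin{proof}[Proof of Theorem \ref{main3}]
\emph{Step 1: the equation.} Let $X^m$ be the Sobolev space of order $m$ of functions on $\p K$ that are even in $x$, with norm $\|\cdot\|_m$. Let $s$ be arc length on $\p K$. For small $u\in X^4$, let $K_u$ be the set bounded by the curve $z+un$, $z\in\p K$. Let $v_u$ be the function with $v_u=0$ on $K_u$, $Lv_u=0$ outside $K_u$ and $U-v_u\in H$. Put $J(u)=\int_{K_u}r-\int_Kr$. For a constant $\vartheta$ to be chosen, consider the functional
\[
E[U-v_u]+\frac\vartheta2J(u)^2-2\tau\int_{\p K_u}r .
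\]
By \eqref{eq:firstvar}, its gradient in $L^2(\p K)$ is
\[
\cF_\tau(u)=(r+u\,n\cdot e_r)(1+\kappa u)\left(|V_u|^2-q^2+\vartheta J(u)-2\tau\cM_u\right),
\]
where $V_u$ and $\cM_u$ are evaluated at $z+un$. Zeros of $\cF_\tau$ solve \eqref{eq:cap}. Pulling back to $\Omega$ and applying the implicit function theorem, we see that $(\tau,u)\mapsto\cF_\tau(u)$ is smooth from a neighborhood of $0$ in $\R\times X^{m+2}$ to $X^m$, for every $m\ge2$.

By \eqref{eq:linspeed}, the operator $A_0=\cF_0'(0)$ is given by
\[
A_0u=-2q^2(\p_nw+\kappa w)+\vartheta r\int_{\p K}ru,
\]
where $w\in H(\Omega)$ solves $Lw=0$ with $w=ru$ on $\p K$. It is symmetric and elliptic of order one. If there is no nonzero even Jacobi field, we take $\vartheta=0$, and $A_0$ is injective. Otherwise we take $\vartheta=1$. If then $A_0u=0$, pairing with $w_0/r$ for an even Jacobi field $w_0\neq0$ gives $\int ru=0$, by Lemma \ref{lem:trans}. So $w$ is a Jacobi field with $\int_{\p K}w=0$, and $u=0$ by the same lemma. In both cases $A_0:X^{m+1}\to X^m$ is an isomorphism for every $m\ge-1$.

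Solving order by order in $\tau$, we find smooth even functions $u_1,\dots,u_{14}$ such that $u^\tau=\sum_i\tau^iu_i$ satisfies
\[
\|\cF_\tau(u^\tau)\|_2\le C\tau^{15}.
\]

\emph{Step 2: the spectrum.} The operator $A(\tau)=\cF_\tau'(u^\tau)$ is a Hessian, so it is symmetric. It has the form
\[
A(\tau)=\tau\,\p_s(\alpha_\tau\p_s)+S(\tau).
\]
Here $\alpha_\tau$ is smooth in $(\tau,s)$ with $\alpha_0=2r$. The operator $S(\tau)$ is built from the Dirichlet-to-Neumann map of $K_{u^\tau}$, multiplications by smooth functions, and a term of rank one. It is smooth in $\tau$ up to $\tau=0$ as a map $X^{m+1}\to X^m$ for $m\ge-1$, and $S(0)=A_0$. For small $\tau>0$, $A(\tau)$ is thus self-adjoint on $X^0$ with domain $X^2$. Its eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ tend to $-\infty$ and are locally Lipschitz in $\tau$.

If $A(\tau)e=\lambda e$ and $\|e\|_0=1$, then
\[
1\le C\|A_0e\|_{-1}\le C(|\lambda|+\tau\|e\|_1).
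\]
So there is $\delta_0>0$ such that $|\lambda|\le\delta_0$ implies $\|e\|_1\ge c/\tau$. In that case, for small $\tau$,
\[
\langle A'(\tau)e,e\rangle\le C\|e\|_1-c\|\p_se\|_0^2\le-c/\tau^2 .
\]
For almost every $\tau$, the derivative of $\lambda_i$ equals $\langle A'(\tau)e,e\rangle$ for a normalized eigenfunction $e$. As a function of $y=1/\tau$, each $\lambda_i$ therefore has derivative at least $c$ almost everywhere on the set where $|\lambda_i|\le\delta_0$.

Let $Y$ be large and $y\in[Y,2Y]$. By what we have just shown, the set of such $y$ with $|\lambda_i|<Y^{-2}$ is an interval of length at most $CY^{-2}$. Moreover $\langle A(\tau)e,e\rangle\le C\|e\|_1-c\tau\|\p_se\|_0^2$ for all $e\in X^2$ with $\|e\|_0=1$. So the min-max principle gives $\lambda_i<-1$ for $i\ge CY$. After removing at most $CY$ intervals of length at most $CY^{-2}$, we are left with at most $CY$ closed \emph{good} intervals, on which $\|e\|_0\le Y^2\|A(\tau)e\|_0$ for all $e\in X^2$.

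The form of $A(\tau)$ gives $\tau\|e\|_4\le C(\|A(\tau)e\|_2+\|e\|_3)$. Interpolating $\|e\|_3$ between $\|e\|_4$ and $\|e\|_0$, we obtain on the good intervals
\[
\|A(\tau)^{-1}\|_{X^2\to X^4}\le C\tau^{-6}.
\]

\emph{Step 3: conclusion.} For good $y$, the map $e\mapsto e-A(\tau)^{-1}\cF_\tau(u^\tau+e)$ is a contraction of a ball of radius $C\tau^9$ in $X^4$, with Lipschitz constant $O(\tau^3)$. Its fixed point gives a zero $u=u^\tau+O(\tau^9)$ of $\cF_\tau$, which depends continuously on $y$ in each good interval. Bootstrapping in \eqref{eq:cap} shows that $u$ is smooth. Since $u=O(\tau)$ in $X^4\subset C^3$, the curvature of $\p K_u$ is positive. By Theorem \ref{main2}(1), $K_u$ is thick if $q$ is close to $1$ and $\tau$ is small.

The Weber number of this ring is $y\,\Theta(u)$, where $\Theta$ is a smooth positive function near $0\in X^4$. It equals $\Xi(y)+O(Y^{-8})$, where $\Xi(y)=y\,\Theta(u^{1/y})$ satisfies $\Xi'(y)\to\Theta(0)>0$ as $y\to\infty$. We apply the intermediate value theorem on each good interval. The values in $\Xi([Y,2Y])$ that are not attained then form a set of measure at most $CY(Y^{-2}+Y^{-8})\le C/Y$. Summing over $Y=2^j$ for large $j$ completes the proof.
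\end{proof}

\end{document}
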